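# Sharp bounds in the Erdős–Szemerédi problem on simple sums and products

Claude

*Autonomous unpublished manuscript*

## Summary

Let $g(k)$ be the least possible number of subset sums plus subset products of a set of $k$ positive integers. Chang proved that $\ln g(k)$ has order $(\ln k)^2/\ln\ln k$, and the constant was known to lie between $\frac12$ and $1$. We determine $g(k)$ itself up to a factor $k^{o(1)}$ (Theorem 1). In particular,
$$\ln g(k)=\frac{(\ln k)^2}{\ln\ln k-\ln\ln\ln k+1+o(1)}.$$
For real or complex numbers we obtain the same leading term, but the denominator becomes $\ln\ln k+O(1)$ (Theorem 2). The method also gives the optimal order, $\ln h/\ln\ln h$, of the exponent in the $h$-fold sum-product problem over $\mathbb C$ (Theorem 3).

## Introduction

For a finite set $A$ of numbers, write $hA$ and $A^h$ for its $h$-fold sum and product sets. Its *simple sums* and *simple products* are
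$$A[1]=\Big\{\sum_{a\in S}a : S\subset A\Big\},\qquad A\{1\}=\Big\{\prod_{a\in S}a : S\subset A\Big\}.$$
For $R\subset\mathbb C$, put
$$g_R(k)=\min_{A\subset R,\ |A|=k}\big(|A[1]|+|A\{1\}|\big),\qquad g=g_{\mathbb N}.$$

Erdős and Szemerédi [E-S] gave an example bounding $g$ from above, and conjectured that $g(k)$ is superpolynomial. This was settled in [C1].

**Theorem** (Chang). *For $\varepsilon>0$ and $k$ large,*
$$k^{(\frac18-\varepsilon)\frac{\ln k}{\ln\ln k}}<g(k)<k^{(1+\varepsilon)\frac{\ln k}{\ln\ln k}}.\tag{0.1}$$

A remark of Ruzsa in the same paper raises $\frac18$ to $\frac12$. We know of no later improvement.

Ruzsa asked whether $g_{\mathbb C}$ is also superpolynomial, and Chang [C2] showed that it is. Chipeniuk [Chi] made this quantitative, using bounds for unit equations.

**Theorem** (Chipeniuk). *For some $c>0$ and all large $k$, $\ g_{\mathbb C}(k)\ge k^{c\ln\ln k/\ln\ln\ln k}$.*

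Our first result closes the gap in (0.1). Let $p_i$ be the $i$-th prime, and set
$$L_m=\big(k\cdot m!\,\ln p_1\cdots\ln p_m\big)^{1/m},\qquad G=G(k)=\min_{m\ge1}\big(k^m+e^{L_m}\big).\tag{0.2}$$

**Theorem 1.** *As $k\to\infty$, $\ g(k)=k^{\frac12+o(1)}\,G(k)$. Consequently*
$$\ln g(k)=\frac{(\ln k)^2}{\ln\ln k-\ln\ln\ln k+1+o(1)}.\tag{0.3}$$

Since $g(\lfloor k/2\rfloor)\le g_{\mathbb Z}(k)\le g(k)$, formula (0.3) also holds for $g_{\mathbb Z}$.

**Theorem 2.** *For $R=\mathbb R$ and for $R=\mathbb C$,*
$$\ln g_R(k)=\frac{(\ln k)^2}{\ln\ln k+O(1)}.\tag{0.4}$$

Thus $g_{\mathbb R}(k)$ is smaller than $g(k)$ by a superpolynomial factor, although their logarithms are asymptotically equal. We do not determine the term $O(1)$.

The last result concerns a fixed number of summands. For $A\subset\mathbb Z$, Bourgain and Chang [B-C] proved $\max(|hA|,|A^h|)\ge|A|^{b(h)}$ with $b(h)\to\infty$. Pálvölgyi and Zhelezov [P-Z] obtained $b(h)=c\ln h/\ln\ln h$. For real sets, [M] and [GGMT] give $b(h)=(\ln h)^c$; see [BSSZ, §1.1]. In the other direction there is the following.

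**Theorem** (Bloom–Sawin–Schildkraut–Zhelezov [BSSZ]). *For each $h\ge3$ there are arbitrarily large $A\subset\mathbb R$ with $\max(|hA|,|A^h|)\le|A|^{C\ln h/\ln\ln h}$.*

These authors expected their exponent to be of the right order. We confirm this.

**Theorem 3.** *There is $c>0$ such that for every $h\ge3$ and every finite $A\subset\mathbb C$,*
$$\max(|hA|,|A^h|)\ge|A|^{c\ln h/\ln\ln h}.$$

As in [C1], we play the multiplicative dimension of $A$ against its sums. For Theorems 1 and 2, Chang's moment inequality is replaced by a count of chains of valuations (Lemma 5), which is exact for smooth numbers. Over $\mathbb C$ we also use the *additive* dimension of $A$, and this makes unit equations unnecessary.

Section 1 contains general lemmas, and Section 2 the lower bound in Theorem 1. Section 3 proves the lower bound in Theorem 2, and Theorem 3. Section 4 gives the examples for the upper bounds.

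*Notation.* We write $\ell=\ln k$, $\ell_2=\ln\ell$, $\ell_3=\ln\ell_2$ and $\mu=\ell/\ell_2$. The letters $C,c$ denote positive absolute constants, which may change from line to line. We put $B_0=B\cup\{0\}$ and $\nu(a)=(v_p(a))_p$, the vector of prime exponents of $a$. The volume of the unit ball in $\mathbb R^m$ is $\omega_m$. If $m\sim\mu$, then
$$m^m=k^{1+o(1)},\qquad C^m=k^{o(1)},\qquad \omega_m=k^{-\frac12+o(1)},\qquad \sum_{i\le m}\ln p_i\sim\ell .$$

## 1. Simple sums and chains

The first lemma passes from simple sums to iterated sums. It replaces the Plünnecke step of [C1]. The subadditivity in its proof goes back to Erdős and Heilbronn [E-H].

**Lemma 4.** *Let $X$ be a finite subset of an abelian group with $|X[1]|\le N$, and let $H\in\mathbb N$. There is $S\subset X$ with $|S|\le3H\ln N$ such that $B=X\setminus S$ satisfies*
$$|HB_0\bmod\Lambda|\le2\,|S[1]\bmod\Lambda|\tag{1.1}$$
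*for every subgroup $\Lambda$. In particular $|HB_0|\le2N$.*

*Proof.* Take $S$ maximal subject to $|S[1]|\ge(1+\frac1{2H})^{|S|}$. Then $|S|\le3H\ln N$.

Put $Y=S[1]$. By maximality, $|(Y+b)\setminus Y|\le|Y|/2H$ for $b\in B$. The function $z\mapsto|(Y+z)\setminus Y|$ is subadditive. Hence each $z\in HB_0$ satisfies $y+z\in Y$ for at least half of all $y\in Y$.

Let $Z\subset HB_0$ be a set of representatives modulo $\Lambda$. Some $y$ has $y+z\in Y$ for at least half of all $z\in Z$, and these elements of $Y$ are incongruent. ∎

*Remark 4.1.* If $B$ contains $j$ elements independent over $\mathbb Z$, then $|HB_0|\ge\binom{H+j}j\ge(H/j)^j$.

Fix weights $w_1,\dots,w_m>0$. A *chain* in $\mathbb R^m$ is a sequence of points $y_0,\dots,y_t$, together with indices $i_1,\dots,i_t$, such that for each $j\ge1$ the $i_j$-th coordinate of $y_j$ is strictly larger than that of every earlier point. Its *weight* is $w_{i_1}+\dots+w_{i_t}$. Put
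$$F_m(n)=\Big|\Big\{x\in\mathbb Z_{\ge0}^m:\sum x_iw_i\le n\Big\}\Big|.$$
Attaching a unit cube to each point shows that, for $n\ge0$,
$$F_m(n)\le\frac{(n+\sum w_i)^m}{m!\,\prod w_i}.\tag{1.2}$$

**Lemma 5.** *If every chain in a finite set $Y\subset\mathbb R^m$ has weight at most $n$, where $n\ge0$, then $|Y|\le F_m(n)$.*

*Proof.* We use induction on $m+|Y|$, as in the Sauer–Shelah lemma. The cases $m=0$ and $Y=\emptyset$ are trivial.

Let $Y'$ be the part of $Y$ where the last coordinate is largest. Then $|Y'|\le F_{m-1}(n)$. Every chain in $Y\setminus Y'$ can be extended by a point of $Y'$, so it has weight at most $n-w_m$. Hence
$$|Y|\le F_{m-1}(n)+F_m(n-w_m)=F_m(n).\qquad∎$$

When $w_i=\ln p_i$ we write $\psi_m(n)$ for $F_m(n)$. This is the number of positive integers up to $e^n$ composed of $p_1,\dots,p_m$. Put
$$V_m(n)=\frac{n^m}{m!\,\ln p_1\cdots\ln p_m},\qquad\text{so that}\qquad V_m(L_m)=k.$$

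**Lemma 6.** *If $m\sim\mu$, $n\sim\mu\ell$ and $\theta$ is bounded, then $\psi_m(n+\theta\ell)=(e^{\theta+\frac12}+o(1))V_m(n)$.*

*Proof.* We have $V_m(n+\theta\ell)=(e^\theta+o(1))V_m(n)$, so we may assume $\theta=0$.

Let $\xi=\sum_{i\le m}u_i\ln p_i$, with the $u_i$ independent and uniform in $[0,1)$. Splitting the points of a simplex into integer and fractional parts gives $V_m(n')=\mathbb E\,\psi_m(n'-\xi)$ for $n'\ge0$. The variable $\xi$ has mean $(\frac12+o(1))\ell$ and variance $o(\ell^2)$.

For $n'=n+(\frac12+\varepsilon)\ell$, this yields $V_m(n')\ge(1-o(1))\psi_m(n)$. For $n'=n+(\frac12-\varepsilon)\ell$, it yields $V_m(n')\le\psi_m(n)+o(\psi_m(n'))$, and $\psi_m(n')=O(V_m(n))$ by (1.2). Let $\varepsilon\to0$. ∎

**Lemma 7.** *Put $\lambda=\ell_2-\ell_3+1$. Then $\ln G=\ell^2/(\lambda+o(1))$. Any $m$ attaining the minimum in (0.2) satisfies $m\sim\mu$ and $L_m\sim\mu\ell$.*

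*Proof.* If $m<\mu/3$, then $L_m\ge\ell^3\ln2$. For $\mu/3\le m\le3\mu$ we have $\frac1m\sum_{i\le m}\ln\ln p_i=\ell_3+o(1)$, so Stirling's formula gives
$$L_m=m\ell\exp\big(\ell/m-\lambda+o(1)\big).\tag{1.3}$$

Fix $\varepsilon>0$. The choice $m=\lceil\ell/(\lambda-\varepsilon)\rceil$ shows that $\ln G\le\ell^2/(\lambda-\varepsilon)+O(\ell)$. Since $me^{\ell/m}$ is decreasing for $m\le\ell$, every $m\le\ell/(\lambda+\varepsilon)$ has $L_m\ge(e^\varepsilon+o(1))\mu\ell>\ln G$.

A minimizing $m$ therefore satisfies $\ell^2/(\lambda+\varepsilon)<m\ell\le\ln G$. This gives the formula for $\ln G$, and also $\ell/m=\lambda+o(1)$. Then (1.3) gives $L_m\sim\mu\ell$. ∎

In particular, (0.3) follows from the first assertion of Theorem 1.

## 2. The lower bound for integers

We begin with the sums.

**Proposition 8.** *Let $B\subset\mathbb N$ be finite and $n\ge1$. Suppose that, for some primes $q_1<\dots<q_m$, the vector $(v_{q_i}(b))_{i\le m}$ takes more than $\psi_m(n)$ values on $B$. Then $|hB_0|>e^n$ for $h=\lceil3np_m\rceil$.*

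*Proof.* Apply Lemma 5 to the vectors $(-v_{q_i}(b))_i$, with weights $\ln p_i$. We obtain $b_0,\dots,b_t\in B$ whose vectors form a chain of weight greater than $n$. Taking a shortest such chain, we have $t\le n/\ln2+1\le3n$.

The sums
$$\sum_{j=1}^tc_jb_j,\qquad0\le c_j<p_{i_j},$$
lie in $hB_0$, and there are more than $e^n$ coefficient vectors. It remains to see that the sums are distinct.

In the difference of two of them, let $e_jb_j$ be the last nonzero term, and put $q=q_{i_j}$. Since $0<|e_j|<p_{i_j}\le q$, this term has smaller $q$-adic valuation than all the others. So the difference is nonzero. ∎

The next three statements concern the products. For a set $I$, let $\Lambda_I$ be the group it generates. Lemma 9 is a form of the deletion–contraction count of lattice points in zonotopes (cf. [St]).

**Lemma 9.** *Let $X$ and $Y$ be finite subsets of an abelian group. Then*
$$|Y+X[1]|\ge\sum_I|Y\bmod\Lambda_I|,$$
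*where $I$ runs over the subsets of $X$ that are independent over $\mathbb Z$.*

*Proof.* Allow $X$ to have repeated elements, and use induction on its size. Torsion elements may be discarded.

Let $x\in X$ have infinite order, and put $Z=Y+(X\setminus\{x\})[1]$. Each coset of $\mathbb Zx$ meeting $Z$ gains a point when $Z$ is replaced by $Z+\{0,x\}$. Thus
$$|Z+\{0,x\}|\ge|Z|+|Z\bmod\mathbb Zx|.$$
By induction, the first term accounts for the sets $I$ not containing $x$. The second, by induction in the quotient group, accounts for those containing $x$. ∎

**Lemma 10.** *Let $X\subset\mathbb Z^r$ be finite. Suppose every projection of $X$ onto at most $j$ coordinates has at most $2^{-r-1}|X|$ points. Then $|tX|\ge\frac12t^j|X|$ for all $t\in\mathbb N$.*

*Proof.* We use compressions (see [G-T]). Replace the intersection of $X$ with each line parallel to a given axis by an initial segment $\{0,1,\dots\}$ of the same size. This preserves $|X|$ and enlarges no coordinate projection. It does not increase $|tX|$, because $|P+Q|\ge|P|+|Q|-1$ in $\mathbb Z$. Repeating, we may assume that $X$ is a down-set in $\mathbb Z_{\ge0}^r$.

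By hypothesis, at least half of the points $x\in X$ have more than $j$ nonzero coordinates. The down-set $tX$ contains $tx$, and hence every $y\ge0$ with $\lceil y_i/t\rceil=x_i$ for all $i$. These boxes are disjoint for distinct $x$, and for such $x$ they have at least $t^j$ points. ∎

**Proposition 11.** *Let $X\subset\mathbb Z^r$ be finite and nonempty, and suppose every subspace of dimension less than $m$ contains at most $(1-\delta)|X|$ of its points. Put $t=\lfloor\sqrt m\rfloor$ and $s=\lceil16m/\delta\rceil$.*

*Then at least $\frac12(|X|/s)^m$ independent $m$-sets $I\subset X$ have the following property. For some $X'\subset X$ with $|X'|\ge|X|/2$, every coset of $\Lambda_I$ contains at most $C_\delta^m$ points of $tX'$. Here $C_\delta$ depends only on $\delta$.*

*Proof.* A generic linear map $\mathbb Z^r\to\mathbb Z^m$ is injective on $tX$ and preserves the independence of $m$-subsets of $X$. So we may assume $r=m$.

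Choose $x_1,\dots,x_s,x$ independently and uniformly from $X$, and put $Q=\sum_{i\le s}x_ix_i^T$. The expected number of draws needed to span $\mathbb R^m$ is at most $m/\delta$. Hence $Q$ is invertible with probability at least $\frac{15}{16}$. In that case let
$$E=\{y:y^TQ^{-1}y\le1\}.$$

Put $\tau=x^T(Q+xx^T)^{+}x$, where $+$ denotes the pseudo-inverse. The $s+1$ quantities of this form, one for each chosen vector, sum to at most $m$. By symmetry, $\mathbb E\tau\le\frac1{16}$. If $Q$ is invertible, then $\tau=\rho/(1+\rho)$ with $\rho=x^TQ^{-1}x$, so $x\notin E$ forces $\tau>\frac12$. The event that $Q$ is invertible and $x\notin E$ therefore has probability at most $\frac18$.

It follows that, with probability at least $1-\frac1{16}-\frac14>\frac12$, the matrix $Q$ is invertible and $X'=X\cap E$ contains at least half of $X$.

For such a sample, let $I\subset\{x_1,\dots,x_s\}$ be a basis whose determinant has the largest absolute value. Take coordinates in which $I$ is the standard basis. Then $Q\ge\mathrm{Id}$, so $E$ contains the unit ball. By the Cauchy–Binet formula, $\det Q\le\binom sm\le2^s$.

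We have $tX'\subset tE$. The unit cubes centred at the points of $tX'$ in one coset of $\Lambda_I=\mathbb Z^m$ have disjoint interiors and lie in $2\sqrt m\,E$. Their number is at most
$$(2\sqrt m)^m\omega_m2^{s/2}\le C_\delta^m.$$
So $I$ has the required property.

Finally, a given $m$-set is contained in the sample with probability at most $(s/|X|)^m$. This gives the stated number of sets $I$. ∎

*Proof of the lower bound in Theorem 1.* Fix $0<\varepsilon<\frac12$. Suppose that, for arbitrarily large $k$, some $A\subset\mathbb N$ with $|A|=k$ has
$$N:=|A[1]|+|A\{1\}|\le k^{\frac12-\varepsilon}G.$$
Then $\ln N\le(1+o(1))\mu\ell$.

Apply Lemma 4, with $H=\lfloor k/\ell^3\rfloor$, to $A$ and to $\nu(A)$. Let $S_1,S_2\subset A$ be the two sets removed. Put $B=A\setminus(S_1\cup S_2)$ and $X=\nu(B)$. Then
$$|B|\ge(1-6/\ell)k,\qquad|HB_0|\le2N,\qquad|HX_0|\le2N.$$
By Remark 4.1, the span of $X$ has dimension $r\le2\mu$. Keeping $r$ prime coordinates that are injective on this span, we regard $X$ as a subset of $\mathbb Z^r$.

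*Step 1.* Put $n=\ln G-\frac12(1+\varepsilon)\ell$. We claim that, for $j\le2\mu$,
$$\text{every projection of $X$ onto $j$ prime coordinates has at most $\psi_j(n)$ points.}\tag{2.1}$$
Otherwise Proposition 8 gives $|hB_0|>e^n$ with $h=O(\ell^4)$. Then
$$|HB_0|\ge\lfloor H/h\rfloor(|hB_0|-1)\ge k^{\frac12-\frac\varepsilon2-o(1)}G>2N,$$
which is impossible.

*Step 2.* Let $m$ be the least integer with $k^m\ge G/2$. Then $m\sim\mu$. Since $k^{m-1}<G/2$, the definition of $G$ gives $L_{m-1}>\ln(G/2)$.

The points of a subspace of dimension less than $m$ are separated by some $m-1$ coordinates. By (2.1) and Lemma 6, such a subspace contains at most
$$\psi_{m-1}(n)=(e^{-\varepsilon/2}+o(1))\,V_{m-1}(\ln(G/2))\le(e^{-\varepsilon/2}+o(1))\,k$$
points of $X$. Thus Proposition 11 applies with $\delta=\varepsilon/4$. It supplies $k^{m-1-o(1)}$ sets $I$.

*Step 3.* Fix $0<\eta<1$ and put $j=\lfloor(1-\eta)\mu\rfloor$. By (1.2),
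$$\psi_j(n)\le(C\ell^2/j)^j=k^{1-\eta+o(1)}.$$
By (2.1), Lemma 10 therefore applies to every $X'\subset X$ with $|X'|\ge|X|/2$. With $t=\lfloor\sqrt m\rfloor$ it gives $|tX'|\ge k^{\frac32-\frac\eta2-o(1)}$. Since $\eta$ is arbitrary, each set $I$ from Step 2 satisfies
$$|tX\bmod\Lambda_I|\ge k^{\frac32-o(1)}.$$

*Step 4.* The sets $S_2$ and $B$ are disjoint, and $tX\subset HX_0$. By Lemma 9 and (1.1),
$$N\ge\big|\nu(S_2)[1]+X[1]\big|\ge\frac12\sum_I|tX\bmod\Lambda_I|\ge k^{m+\frac12-o(1)}\ge k^{\frac12-o(1)}G.$$
This is a contradiction. ∎

## 3. Complex numbers

Removing $0$ from $A$ affects only the constants in Theorems 2 and 3. Let $\Delta$ be the product of the elements of $A$ and of their nonzero differences. By the Nullstellensatz there is a ring homomorphism $\mathbb Q[A,\Delta^{-1}]\to\overline{\mathbb Q}$. It is injective on $A$, sends no element of $A$ to $0$, and does not increase any number of sums or products.

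So we may assume that $A\subset K^*$ for a number field $K$. We write $\mathbb E_\sigma$ for the average over the embeddings $\sigma:K\to\mathbb C$. All constants are independent of $K$.

We say that $B\subset K^*$ has *dimension at most $m$* if both of the following hold:

- the $\mathbb Q$-linear span of $B$ has dimension at most $m$;
- the quotients $b/b'$ generate a multiplicative group of rank at most $m$.

The first lemma combines the integrality of the norm with Dudley's sampling argument [D].

**Lemma 12.** *Let $W$ be a finite set of units of $K$, contained in a $\mathbb Q$-subspace $V$ of dimension $D$. If $\mathbb E_\sigma\big|\ln|\sigma u|\big|\le1$ for all $u\in W$, then $|W|\le C^D$.*

*Proof.* Let $u\ne u'$ lie in $W$. Then $\mathbb E_\sigma\ln^+|\sigma(u-u')|\le2+\ln2<3$. Also $\mathbb E_\sigma\ln|\sigma(u-u')|\ge0$, because $u-u'$ is a nonzero algebraic integer. By Markov's inequality, at least half of all $\sigma$ satisfy
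$$|\sigma u|\le e^4\qquad\text{and}\qquad|\sigma u-\sigma u'|>e^{-12}.$$
There is a fixed grid of $C$ real lines in $\mathbb C$ such that any two such numbers $\sigma u,\sigma u'$ are strictly separated by one of the lines.

Choose $t=\lceil2\log_2|W|\rceil$ embeddings independently at random. With positive probability, every pair $u\neq u'$ is separated under one of them. The points of $W$ are then pairwise strictly separated by at most $Ct$ affine hyperplanes in $V\otimes\mathbb R$.

These hyperplanes determine at most $\sum_{j\le D}\binom{Ct}j\le(e(Ct+D)/D)^D$ regions. Hence $x=D^{-1}\ln|W|$ satisfies $x\le\ln(C(x+1))$, and so $x$ is bounded. ∎

The next proposition is a substitute for prime factorization.

**Proposition 13.** *Let $B\subset K^*$ be finite, of dimension at most $m$, and let $M\ge1$. There are valuations $v_1,\dots,v_s$ at prime ideals and embeddings $\sigma_1,\dots,\sigma_r$, with $s+r\le m$, for which the following holds. Some $B'\subset B$ with*
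$$|B'|\ge C^{-m}M^{-r}|B|$$
*admits an injection $y:B'\to\mathbb Z^{s+r}$ such that*
$$\begin{aligned}y_i(b)>y_i(b')&\ \Longrightarrow\ v_i(b)<v_i(b')&&(1\le i\le s),\\ y_{s+i}(b)>y_{s+i}(b')&\ \Longrightarrow\ |\sigma_ib|>e^M|\sigma_ib'|&&(1\le i\le r).\end{aligned}\tag{3.1}$$

*Proof.* Let $\Gamma$ be the group generated by the quotients $b/b'$, and let $U$ be its subgroup of units. Let $r$ and $s$ be the ranks of $U$ and $\Gamma/U$. Choose $v_1,\dots,v_s$ whose common kernel in $\Gamma$ is $U$.

By Dirichlet's theorem, the functionals $\ln|\sigma(\cdot)|$ span the dual of $U\otimes\mathbb R$. Choose $r$ of them, given by $\sigma_1,\dots,\sigma_r$, whose determinant has the largest absolute value. Put $\phi(u)=(\ln|\sigma_iu|)_{i\le r}$. For $u\in U$ and every $\sigma$, write
$$\ln|\sigma u|=c_\sigma\cdot\phi(u),\qquad c_\sigma\in\mathbb R^r.$$
By maximality, every square minor of the matrix with rows $c_\sigma$ has absolute value at most $1$.

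Let $T=\mathbb E_\sigma\,c_\sigma c_\sigma^T$ and $d=[K:\mathbb Q]$. By Cauchy–Binet, each principal minor of $T$ of order $j$ is at most $d^{-j}\binom dj\le1/j!$. Therefore
$$\det(\mathrm{Id}+rT)\le\sum_j\binom rj\frac{r^j}{j!}\le(2e)^r.\tag{3.2}$$

Define $y_i=-v_i$ and $y_{s+i}(b)=\lfloor M^{-1}\ln|\sigma_ib|\rfloor$. We claim that each fibre of $y$ in $B$ has at most $C^mM^r$ elements.

Quotients within a fibre lie in $U$. So if $r=0$, the claim follows from Lemma 12 after dividing by one element of the fibre.

Suppose $r\ge1$, and fix $b_0$ in the fibre. The points $\phi(b/b_0)$ lie in the ball of radius $M\sqrt r$. Consider the ellipsoid
$$E=\{x:x^T(\mathrm{Id}+rT)x\le r\}.$$
It lies in the ball of radius $\sqrt r$, and by (3.2) it occupies at least a fraction $(2e)^{-r/2}$ of that ball. Take a maximal family of the points $\phi(b/b_0)$ whose differences lie outside $E$. The translates of $\frac12E$ by these points are disjoint, so the family has at most $(2M+1)^r(2e)^{r/2}$ members.

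Every $b$ in the fibre has $\phi(b/b_1)\in E$ for one of the corresponding elements $b_1$. The unit $u=b/b_1$ then satisfies
$$\mathbb E_\sigma(\ln|\sigma u|)^2=\phi(u)^TT\phi(u)\le1,$$
and it lies in $b_1^{-1}\operatorname{span}_{\mathbb Q}B$. By Lemma 12, each $b_1$ accounts for at most $C^m$ elements $b$. This proves the claim.

Now choose one element from each fibre, and keep those for which $(y_{s+1},\dots,y_{s+r})$ lies in the most popular class modulo $2$. The resulting set $B'$ satisfies (3.1). ∎

**Proposition 14.** *Let $B\subset K^*$ be finite, of dimension at most $m$. Let $n\ge1$, and let $q\ge3n$ be an integer. If $|hB_0|\le e^n$ for $h=q^2$, then*
$$|B|\le\big(C(n/m+\ln q)\big)^m.$$

*Proof.* Apply Proposition 13 with $M=2\ln q$. Give the first $s$ coordinates weight $\ln2$, and the other $r$ coordinates weight $\ln q$.

Suppose $y(B')$ contains a chain of weight greater than $n$. A shortest one comes from elements $b_0,\dots,b_t$ with $t\le3n\le q$. The sums
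$$\sum_{j=1}^tc_jb_j,\qquad0\le c_j<\exp(w_{i_j}),$$
lie in $hB_0$.

In the difference of two of them, consider the last nonzero term $e_jb_j$. If $i_j\le s$, then $e_j=\pm1$, and this term has smaller valuation at $v_{i_j}$ than all the others. If $i_j>s$, then by (3.1) it exceeds the sum of the absolute values of the others under the corresponding embedding. So the sums are distinct, and $|hB_0|>e^n$, a contradiction.

Put $x=n+m\ln q\ge m$. Lemma 5 and (1.2) now give
$$|B|\le C^m(2\ln q)^r\,\frac{x^{s+r}}{(s+r)!\,(\ln2)^s(\ln q)^r}\le C^m\frac{x^m}{m!}\le\Big(\frac{Cx}m\Big)^m.\qquad∎$$

The factor $(\ln q)^r$ lost in Proposition 13 is recovered here from the weights. This cancellation is what gives the bounded error in (0.4).

*Proof of the lower bound in Theorem 2.* Let $|A|=k$, $N=|A[1]|+|A\{1\}|$ and $n=\ln2N$. We may assume $n\le\ell^2$.

Apply Lemma 4, with $H=\lfloor k/\ell^3\rfloor$, in the groups $K$ and $K^*$. We obtain $B\subset A$ with $|B|\ge k/2$ such that $HB_0$ and $(B\cup\{1\})^H$ both have at most $e^n$ elements.

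Put $m=\lceil n/(\ell-6\ell_2)\rceil$. Since
$$\big(H/(m+1)\big)^{m+1}\ge(k/\ell^6)^{m+1}>e^n,$$
Remark 4.1 shows that $B$ has dimension at most $m$.

Apply Proposition 14 with $q=\lceil3\ell^2\rceil$. As $n/m\le\ell$, it gives $k/2\le(C\ell)^m$. Thus $m\ge\ell/(\ell_2+C)$, and
$$n\ge(m-1)(\ell-6\ell_2)\ge\frac{\ell^2}{\ell_2+C}.\qquad∎$$

For Theorem 3 we need the weak polynomial Freiman–Ruzsa theorem. Its use on the multiplicative side follows [P-Z] and [M]. We use it on the additive side as well.

**Theorem** (Gowers–Green–Manners–Tao [GGMT]). *Let $Z\subset\mathbb Z^D$ be finite, with $|Z+Z|\le R|Z|$ and $R\ge2$. Then some $Z'\subset Z$ with $|Z'|\ge R^{-C}|Z|$ lies in a coset of a subgroup of rank at most $C\ln R$.*

*Proof of Theorem 3.* We may assume that $h$ is large and $|A|\ge2$. Suppose that $|hA|,|A^h|\le|A|^\beta$, where $\beta=c\ln h/\ln\ln h$. Put $J=\lfloor\log_2h\rfloor$ and $R=|A|^{\beta/J}$. Since $|hA|>h$, we have $R\ge2$.

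For some $j<J$, the iterated sum set $Z=2^jA$ satisfies $|Z+Z|\le R|Z|$. Take $Z'$ as in the theorem above. Then
$$|A+Z'|\le|Z+Z|\le R^{C+1}|Z'|,$$
so $A$ meets at most $R^{C+1}$ cosets of an additive subgroup of rank at most $C\ln R$.

The same argument applies in the multiplicative group generated by $A$, taken modulo torsion. Intersecting an additive and a multiplicative coset, we find $B\subset A$ with $|B|\ge R^{-C}|A|$, of dimension at most $m=\lceil C\ln R\rceil$.

Put $t=\lceil\ln h\rceil$, and apply Proposition 13 with $M=\ln2t$. By (3.1), in any solution of
$$b_1+\dots+b_t=b_{t+1}+\dots+b_{2t},\qquad b_j\in B',\tag{3.3}$$
the largest value of each coordinate $y_i$ is attained at least twice.

We can now use the moment argument of [C1, Propositions 6 and 8]. Regard each $b\in B'$ as a character $\chi_b$ of the torus dual to $\Lambda_{B'}$. For $S\subset B'$ put $f_S=\sum_{b\in S}\chi_b$. Then $\|f_S\|_{2t}^{2t}$ counts the solutions of (3.3) in $S$.

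Partition $S$ into the level sets $S_u$ of one coordinate $y_i$. Every solution has two variables in the same $S_u$, so by Hölder's inequality
$$\|f_S\|_{2t}^{2t}\le\binom{2t}2\sum_u\int|f_{S_u}|^2|f_S|^{2t-2}\le2t^2\,\|f_S\|_{2t}^{2t-2}\sum_u\|f_{S_u}\|_{2t}^2.$$
Using each coordinate in turn, we get $\|f_{B'}\|_{2t}^2\le(2t^2)^m|B'|$. The Cauchy–Schwarz inequality then gives
$$|hA|\ge|tB'|\ge\Big(\frac{|B'|}{(2t^2)^m}\Big)^t\ge\big(|A|\,R^{-C\ln t}\big)^t.$$
If $c$ is small enough, then $R^{C\ln t}\le|A|^{1/2}$. Hence $|hA|\ge|A|^{t/2}>|A|^\beta$, a contradiction. ∎

## 4. The examples

For integers we replace the box of exponents in [E-S] by the simplex for which Lemma 5 is sharp.

**Proposition 15.** $g(k)\le k^{\frac12+o(1)}G$.

*Proof.* Let $m$ attain the minimum in (0.2). Fix $0<\varepsilon<\frac12$ and put $n=L_m-(\frac12-\varepsilon)\ell$. By Lemmas 6 and 7, $\psi_m(n)=(e^\varepsilon+o(1))k$. So we can choose a set $A$ of $k$ integers up to $e^n$ composed of $p_1,\dots,p_m$. Clearly
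$$|A[1]|\le ke^n+1\le k^{\frac12+\varepsilon}G+1.$$

Put $n'=n+\sum_{i\le m}\ln p_i$ and $\beta_i=n'/(m\ln p_i)\ge1$. Then $\prod_i\beta_i\le V_m(n')\le Ck$. By (1.2), the number of $a\in A$ divisible by $p_i^j$ is at most
$$\psi_m(n-j\ln p_i)\le V_m(n')e^{-j/\beta_i}\le Cke^{-j/\beta_i}.$$
Hence $\sum_{a\in A}v_{p_i}(a)^2\le Ck\beta_i^2$.

Let $P$ be the $m\times(k+m)$ matrix whose columns are the vectors $\nu(a)$ and the standard basis. By Hadamard's inequality, $\det PP^T\le\prod_i(Ck\beta_i^2)$.

The set $\nu(A)[1]+[0,1)^m$ has volume $|A\{1\}|$. It lies in the image under $P$ of the ball of radius $\sqrt{k+m}$. Therefore
$$|A\{1\}|\le\omega_m(k+m)^{m/2}(Ck)^{m/2}\prod_i\beta_i\le k^{m+\frac12+o(1)}\le k^{\frac12+o(1)}G.$$
Let $\varepsilon\to0$. ∎

The real example adapts the box of units in [BSSZ]. We add split primes, as in [A+] and [ZZW], so that the multiplicative rank can be at least twice the degree.

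We use the following case of the Golod–Shafarevich theorem (see [A+, §2.1], with $|T|=8$ and $|S|=4$ there). There is an infinite totally real pro-$2$ extension of $\mathbb Q$, unramified outside a finite set of odd primes, in which three primes $q_1,q_2,q_3$ split completely.

It has subfields $K\subset\mathbb R$ of every degree $d=2^j$. Since the ramification is tame, their discriminants are at most $C_0^d$ for a constant $C_0\geq1$. For $d\ge2$, the product $h_KR_K$ of the class number and the regulator is at most the discriminant [BSSZ, proof of Lemma 3.1].

**Proposition 16.** *For large $k$, $\ \ln g_{\mathbb R}(k)\le\ell^2/(\ell_2-C)$.*

*Proof.* Put $Y=\lfloor c_1\ell\rfloor$, with $c_1>0$ a small constant chosen below. Put
$$m=\Big\lceil\frac{\ell}{\ln(Y/C_0)}\Big\rceil=\frac{\ell}{\ell_2+O(1)}.$$
Take $K$ as above with $m/4<d\le m/2$, and let $\sigma_1,\dots,\sigma_d$ be its embeddings. Choose $s=m-d+1\le3d$ prime ideals dividing $q=q_1q_2q_3$, with valuations $v_1,\dots,v_s$.

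Consider the positive $u\in K$ that are units at all other prime ideals. The map
$$u\longmapsto\big(\ln|\sigma_1u|,\dots,\ln|\sigma_{d-1}u|,\ v_1(u),\dots,v_s(u)\big)$$
identifies them with a lattice in $\mathbb R^m$ of covolume at most $h_KR_K\le C_0^m$.

Some translate of $[0,Y]^m$ contains at least $(Y/C_0)^m\ge k$ lattice points. Subtracting one of them, we find $k$ lattice points in $[-Y,Y]^m$. Let $A\subset\mathbb R$ be the corresponding numbers.

*Products.* Two lattice points in a cube of side $\frac12$ differ by a unit $u$ with $\mathbb E_\sigma\big|\ln|\sigma u|\big|\le1$. By Lemma 12, such a cube contains at most $C^d$ lattice points. The set $A\{1\}$ maps into $[-kY,kY]^m$, so
$$|A\{1\}|\le(CkY)^m=k^{m+O(1)}.$$

*Sums.* For $a\in A$, the number $q^Ya$ is an algebraic integer. We have $|\sigma_ia|\le e^Y$ for $i<d$, and taking norms gives $|\sigma_da|\le q^{sY}e^{dY}$. Thus $q^Y\cdot A[1]$ consists of algebraic integers in a box $|\sigma_ix|\le X_i$, where $X_i\ge1$ and
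$$X^d:=\prod_iX_i\le k^de^{CmY}.$$

Cut the $i$-th side into at most $3X$ intervals of length less than $X_i/X$. Two algebraic integers in the same small box have a difference of norm less than $1$ in absolute value, so they are equal. Since $d\le m/2$, we obtain
$$|A[1]|\le3^dk^de^{CmY}\le k^m$$
once $c_1$ is small enough.

Hence $\ln g_{\mathbb R}(k)\le m\ell+O(\ell)\le\ell^2/(\ell_2-C)$. ∎

Proposition 15 completes the proof of Theorem 1. Since $g_{\mathbb C}\le g_{\mathbb R}$, Proposition 16 completes the proof of Theorem 2.

## References

[A+] N. Alon, T. F. Bloom, W. T. Gowers, D. Litt, W. Sawin, A. Shankar, J. Tsimerman, V. Wang and M. M. Wood, Remarks on the disproof of the unit distance conjecture, arXiv:2605.20695.

[BSSZ] T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, The sum-product conjecture is false for real numbers, arXiv:2605.28781.

[B-C] J. Bourgain and M.-C. Chang, On the size of $k$-fold sum and product sets of integers, *J. Amer. Math. Soc.* **17** (2004), 473–497.

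[C1] M.-C. Chang, The Erdős–Szemerédi problem on sum set and product set, *Ann. of Math.* **157** (2003), 939–957.

[C2] M.-C. Chang, On sums and products of distinct numbers, *J. Combin. Theory Ser. A* **105** (2004), 349–354.

[Chi] K. Chipeniuk, Sums and products of distinct sets and distinct elements in $\mathbb C$, *Integers* **10** (2010), 639–667; arXiv:0902.3506.

[D] R. M. Dudley, Central limit theorems for empirical measures, *Ann. Probab.* **6** (1978), 899–929.

[E-H] P. Erdős and H. Heilbronn, On the addition of residue classes mod $p$, *Acta Arith.* **9** (1964), 149–159.

[E-S] P. Erdős and E. Szemerédi, On sums and products of integers, in *Studies in Pure Mathematics*, Birkhäuser, Basel, 1983, 213–218.

[GGMT] W. T. Gowers, B. Green, F. Manners and T. Tao, On a conjecture of Marton, *Ann. of Math.* **201** (2025), 515–549.

[G-T] B. Green and T. Tao, Compressions, convex geometry and the Freiman–Bilu theorem, *Q. J. Math.* **57** (2006), 495–504.

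[M] A. Mudgal, An Elekes–Rónyai theorem for sets with few products, *Int. Math. Res. Not.* (2024).

[P-Z] D. Pálvölgyi and D. Zhelezov, Query complexity and the polynomial Freiman–Ruzsa conjecture, *Adv. Math.* **392** (2021), 108043.

[St] R. P. Stanley, A zonotope associated with graphical degree sequences, in *Applied Geometry and Discrete Mathematics*, Amer. Math. Soc., 1991, 555–570.

[ZZW] K. Zhang, Y. Zeng and Y. Wang, Ideal-smooth sets and an explicit upper bound for the real sum-product exponent, arXiv:2610.05725.
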